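# Strong dream resolution and the classical algorithm on quasi-excellent schemes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a dream (memoryless) resolution of an arbitrary noetherian quasi-excellent stack of characteristic zero with a boundary. The stack need not be reduced, equidimensional or catenary. The resolution is strong in the sense of Hironaka: the stack is normally flat along the support of each center, and the result is normally flat along its regular reduction. The same method extends the classical invariant and algorithm of Bierstone and Milman to all quasi-excellent schemes of characteristic zero, with no induction on codimension. This answers a question recorded by Temkin.

## 1. Introduction

### 1.1. Background and motivation

**1.1.1. Motivation and main results.** Temkin [T25] proved that every reduced, locally equidimensional excellent stack of characteristic zero has a dream resolution, that is, one in which each center is computed from the current stack alone. He points out two limitations. The method does not resolve non-reduced schemes, as Abramovich's example $V(x^2,y^2,xyz)$ shows. It also leaves open whether the classical algorithms and their invariants extend to quasi-excellent (qe) schemes [T25, §1.1.2]. We remove both limitations.

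A *pair* $(Z,E)$ consists of a noetherian qe scheme or stack $Z$ of characteristic zero and a finite ordered family $E$ of effective Cartier divisors. A closed subscheme $V$ is *permissible* if:

- $V$ is regular and $Z$ is normally flat along $V$;
- at each $z\in V$, the divisors through $z$ that do not locally contain $V$ are cut out by part of a regular system of parameters of $\mathcal O_{V,z}$.

The pair is *resolved* at $z$ if $Z_{\rm red}$ is permissible at $z$. For reduced $Z$ this means that $Z$ is regular and $E$ has simple normal crossings (snc).

A sequence of blowings up is *functorial* if it commutes with all regular morphisms, up to omitting empty centers and empty divisors.

**Theorem 1.1.** *Every pair $(Z,E)$ carries an upper semicontinuous function $\operatorname{inv}$ and, unless it is resolved, a canonical weighted center. Both depend only on the pair. The sequence of stack-theoretic blowings up of the successive canonical centers has the following properties.*

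*(i) Each center has nowhere dense permissible support, and each step lowers the maximum of $\operatorname{inv}$ on the non-resolved locus.*

*(ii) The sequence is finite and ends with a resolved pair $(Z_n,E_n)$, where $E_n$ consists of the transforms of $E$ and of the exceptional divisors.*

*(iii) The sequence is trivial over the resolved locus of $(Z,E)$.*

*(iv) The sequence is functorial.*

If history is allowed, ordinary blowings up suffice.

**Theorem 1.2.** *Let $(Z,E)$ be a pair. In every year of the classical algorithm, the invariant $(h,s_0;\nu_1,s_1;\dots)$ of §3.2, computed in the completed local rings, is well defined and upper semicontinuous. The algorithm is a finite functorial sequence of ordinary blowings up with nowhere dense permissible centers, and it ends with a resolved pair. It is trivial over the resolved locus of $Z\setminus E$.*

**Theorem 1.3.** *Let $X$ be a noetherian regular excellent scheme of characteristic zero with an ordered snc boundary. Let $\mathcal I$ be an ideal with nowhere dense vanishing locus, and let $d\ge1$. The classical invariant of the marked ideal $(\mathcal I,d)$ is well defined and upper semicontinuous in every year. It yields a finite functorial sequence of blowings up along permissible centers in the loci of order $\ge d$, after which the controlled transform of $\mathcal I$ has order $<d$ everywhere. For $d=1$ this is a principalization.*

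**1.1.2. Comparison to other dream algorithms.** Dream resolution was discovered in [ATW] and [McQ], and excellent schemes are treated in [McQ] and [T25]. The closest result to Theorem 1.1 is due to Włodarczyk [W26, Theorem 1.6], who adds a boundary. His non-embedded algorithm requires $Z$ to be reduced and formally equidimensional, and other reduced schemes are first normalized.

None of these theorems provides normal flatness. For hypersurfaces our local centers are the usual ones, up to scaling. In general they are different.

**1.1.3. Comparison to the classical methods.** Hironaka [Hi] obtained permissible centers for schemes of finite type over a local qe ring, and Bierstone and Milman [BM97] did so canonically for varieties. Functorial resolution of qe schemes with regular centers is due to Temkin [T12, T18]. It uses an induction on codimension, which changes the algorithm.

In Theorems 1.2 and 1.3 we run the recursion of [BM97, BM08] itself. Its published versions differ in bookkeeping, such as the normalization of the Hilbert–Samuel function and the choice of embedding dimension. We fix one version in §3.2. I know of no earlier functorial resolution with normally flat centers for all qe schemes of characteristic zero.

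### 1.2. The methods

**1.2.1. Admissible centers.** We call a weighted center admissible for an ideal $I$ if $I$ has a standard basis whose elements have weighted order at least their ordinary order. Theorem 2.5 shows that a single normalized basis tests this condition for all centers, even after a non-local regular base change. Normalized bases go back to Hironaka, and the theorem is a weighted counterpart of the presentation of the Hilbert–Samuel function in [BM97].

**1.2.2. Spreading out.** The obstacle described in [T25] is that formal maximal contacts at different points are unrelated. We do not try to relate them. Given a dense set of points of an irreducible closed subset, we take the ultraproduct of their formal transversal slices (compare [Sch]). This ring is a regular extension of the local ring at the generic point, and the unrelated maximal contacts define a maximal contact on it. The argument applies equally to the weighted and the classical invariant.

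**1.2.3. Other ingredients.** We borrow the following ideas.

- The distinction between free and boundary parameters, uniqueness through admissibility, and the computation of the drop at the vertex come from [W22]; see also [ABQTW].
- Algebraization by schematic closure is as in [T25].
- The use of properness for termination in unbounded dimension appears in [W26].
- Proposition 3.3 is a version of Hironaka's trick.
- Our normalization of the Hilbert series is modelled on [CJS].

**1.2.4. Overview of the paper.** Section 2 relates centers to the Hilbert–Samuel function. Section 3 constructs both invariants for complete local rings. Section 4 passes to qe schemes and proves the main theorems.

### 1.3. Conventions

Rings are noetherian $\mathbb Q$-algebras, and systems of parameters are always regular. Sequences and power series are ordered lexicographically. We use three standard facts.

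**(F1)** A flat local homomorphism of complete local $\mathbb Q$-algebras with regular closed fiber is regular [An]. In particular, regular local homomorphisms remain regular after completion.

**(F2)** Let $(A,\mathfrak m,k)$ be normally flat along $\mathfrak p$, where $A/\mathfrak p$ is regular with parameters $\zeta$. Then $\operatorname{gr}_{\mathfrak m}A=(\operatorname{gr}_{\mathfrak p}A\otimes k)[\zeta]$ is a polynomial extension [Hi, Ch. II].

**(F3)** The last variables form a regular sequence modulo a homogeneous ideal if and only if they do so modulo its reverse lexicographic leading ideal [Ei, Theorem 15.13].

## 2. Centers and the Hilbert–Samuel function

### 2.1. Charts and embeddings

A *chart* is a complete regular local ring $(R,\mathfrak m)$ with a subset $B$ of a system of parameters, whose elements are taken up to units. An element $t$ is *free* if $(B,t)$ is part of a system of parameters. A derivation is *logarithmic along $B$* if it preserves the ideals $(e)$ for $e\in B$.

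A *morphism* of charts is a regular homomorphism $R\to R'$, not necessarily local, such that $B'$ consists of the members of $B$ that are non-units in $R'$. It is a completed localization followed by a map $k[[x]]\to k'[[x,y]]$. Hence every derivation of $R$ extends to $R'$.

Applying partial derivatives, we see that the members of a system of parameters of $R$ lying in $\mathfrak m'$ are part of a system of parameters of $R'$, and that $\operatorname{ord}_{R'}\le\operatorname{ord}_R$. Local morphisms preserve orders. All morphisms preserve the orders $\operatorname{ord}_e$ along $e\in B'$.

Let $A$ be a complete local ring with finitely many given divisors through its closed point. An *embedding* of $A$ is an isomorphism $A=R/I$, where $R$ is a chart, $I\ne0$, and $B$ consists of lifts of equations of the given divisors. Embeddings exist by Cohen's theorem, using one variable for each divisor.

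**Lemma 2.1.** *(i) Two embeddings of the same dimension are isomorphic over $A$.*

*(ii) If $A=R/I$ and $A\to A'$ is a regular homomorphism to a complete local ring, there is a morphism $R\to R'$ with $A'=R'/IR'$.*

*Proof.* (i) Lift a coefficient field of $A$ to both charts, and scale the boundaries to have the same images in $A$. Complete the second boundary to a system of parameters. The images of the added parameters span $\mathfrak m_A/(\mathfrak m_A^2+(B))$. Their lifts to the first chart can therefore be adjusted by elements of $I$ so that they complete $B$ to a system of parameters.

(ii) After a completed localization we may assume the map is local. Write $R=k[[x]]$, extend $k$ to a coefficient field $k'$ of $A'$, and lift parameters $y$ of the closed fiber. Then $k'[[x,y]]/(I)\to A'$ is a surjection of flat $A$-algebras which is bijective on closed fibers, so it is bijective. ∎

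### 2.2. Centers

**2.2.1. Presentations.** Let $x$ be a system of parameters of $R$ and let $w\in\mathbb Q_{\ge0}^n$. The *center* with *presentation* $(x,w)$ is the monomial valuation $v$ for which $\{v\ge a\}$ is generated by the $x^\gamma$ with $w\cdot\gamma\ge a$. Its *support* is cut out by the parameters of positive weight.

The multiset of weights is determined by the filtration on $\mathfrak m/\mathfrak m^2$. If we divide $R$ by some members of a presentation, the remaining members present the induced center $\bar v$.

**Lemma 2.2.** *(i) If $x'$ is a system of parameters with $v(x'_j)\ge w_j$ for all $j$, then $(x',w)$ presents $v$.*

*(ii) Let $P$ be part of a presentation whose remaining weights are at most $u>0$. If $v(t)\ge u$ and $(P,t)$ is part of a system of parameters, then $(P,t)$ is part of a presentation, in which $t$ has weight $u$.*

*(iii) If $u\ge0$ and a derivation $D$ satisfies $v(Dx_j)\ge w_j-u$ for all $j$, then $D$ lowers $v$ by at most $u$.*

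*Proof.* The automorphism $x\mapsto x'$ maps each ideal $\{v\ge a\}$ into itself, hence onto itself by the noetherian property. This proves (i). In (ii), the linear part of $t$ involves a parameter outside $P$, necessarily of weight $u$, and we exchange that parameter for $t$. Part (iii) follows from the Leibniz rule. ∎

**2.2.2. Marked families.** A *family* $\mathcal G$ is a finite list of pairs $(f,d)$ with $f\in R$ and $d$ a positive integer, called the *mark*. Put $v(\mathcal G)=\min v(f)/d$, and define $\operatorname{ord}\mathcal G$ and $\operatorname{ord}_e\mathcal G$ in the same way.

If $\operatorname{ord}\mathcal G=1$, a *contact* of $\mathcal G$ is an element of order one of the form $D_1\cdots D_{d-1}f$, where $(f,d)\in\mathcal G$ and the $D_j$ are derivations. For a parameter $t$ and a derivation $\partial$ with $\partial t=1$, the *coefficient family* on $R/(t)$ is
$$C(\mathcal G)=\{(\partial^jf|_{t=0},\,d-j):(f,d)\in\mathcal G,\ 0\le j<d\}.$$

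**Lemma 2.3.** *Suppose that $t$ has weight $u>0$ in a presentation of $v$ and that $\partial$ lowers $v$ by at most $u$. Then $v(\mathcal G)\ge u$ if and only if $\bar v(C(\mathcal G))\ge u$.*

*Proof.* The direct implication is clear. The ring endomorphism $\pi=\sum(-t)^j\partial^j/j!$ kills $t$ and does not lower $v$, so $v(\pi g)\ge\bar v(g|_{t=0})$. The converse now follows from the identity $f=\sum t^j\pi(\partial^jf)/j!$. ∎

### 2.3. Samuel families

**2.3.1. The normalized Hilbert series.** For $A=R/I$, let $c$ be the largest height of a minimal prime of $I$, and put
$$H_A=\sum_j\dim(\mathfrak m_A^j/\mathfrak m_A^{j+1})\tau^j,\qquad \chi=(1-\tau)^{\dim R}H_A,\qquad h=(1-\tau)^{-c}\chi .$$
The series $h$ depends only on $A$, because $\dim R-c$ is the smallest dimension of a component of $\operatorname{Spec}A$.

For a morphism $R\to R'$ with $I'=IR'\ne R'$, we write $c',\chi',h'$ for the corresponding data. Flatness gives $c'\le c$, with equality if all minimal primes of $I$ map into $\mathfrak m'$.

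A center $v$ is *$I$-admissible* if the ideal of initial forms $\operatorname{in}(I)\subset\operatorname{gr}_{\mathfrak m}R$ is generated by initial forms of elements $g\in I$ with $v(g)\ge\operatorname{ord}g$.

**Lemma 2.4.** *Suppose that $\mathfrak p\supset I$, that $R/\mathfrak p$ is regular, and that $A$ is normally flat along $\mathfrak p$. Then the $\mathfrak p$-adic valuation is $I$-admissible and $\mathfrak p$ contains every minimal prime of $I$. If a morphism maps $\mathfrak p$ into $\mathfrak m'$, then $\chi'=\chi$ and $h'=h$.*

*Proof.* Admissibility follows from (F2). The only associated prime of $A/\mathfrak p^jA$ is $\mathfrak p$, so $A\to A_{\mathfrak p}$ is injective. This gives the second claim and $c'=c$. Finally, (F2) gives
$$\chi=(1-\tau)^{\operatorname{ht}\mathfrak p}\sum_j\operatorname{rank}(\operatorname{gr}^j_{\mathfrak p}A)\,\tau^j,$$
and the right side is unchanged by the base change. ∎

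**2.3.2. Normalized bases.** A subset $\Theta\subset B$ is *transversal* if its linear forms are a regular sequence on $\operatorname{gr}A$. Fix such a subset, possibly empty.

A *test center* is a center with a presentation that contains $B$ and has weights $\le1$ outside $\Theta$. A *Samuel family* is a family $\mathcal H$ such that a test center $v$ is $I$-admissible exactly when $v(\mathcal H)\ge1$. Testing centers with equal weights shows that $\operatorname{ord}\mathcal H=1$.

Write $R=k[[x]]$, where the list $x$ ends with $\Theta$. Consider the reverse lexicographic leading ideal of $\operatorname{in}(I)$. Let $\Lambda$ be the set of exponents of its minimal generators, and let $\Delta$ be the set of exponents of monomials outside it. The monomials $x^\beta$ with $\beta\in\Delta$ form a basis of $\operatorname{gr}A$. So there are unique elements
$$f_\alpha=x^\alpha-\sum_{\beta\in\Delta,\ |\beta|\ge|\alpha|}c_{\alpha\beta}x^\beta\in I\qquad(\alpha\in\Lambda,\ c_{\alpha\beta}\in k).$$
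We call them the *normalized basis*. Their initial forms are a Gröbner basis of $\operatorname{in}(I)$. By (F3), no $x^\alpha$ involves $\Theta$, so $\Delta=\Delta_0\times\mathbb N^\Theta$.

**Theorem 2.5.** *Let $R\to R'$ be a morphism with $I'\ne R'$. Then $\chi'\le\chi$. If equality holds, then $\Theta'=\Theta\cap B'$ is transversal and $\{(f_\alpha,|\alpha|)\}$ is a Samuel family for $I'$.*

*In particular, $h'\le h$, with equality if and only if $\chi'=\chi$ and $c'=c$.*

*Proof.* For each $x_i\notin\Theta$, introduce a variable $\xi_i$ and extend $\partial/\partial x_i$ to a derivation $\partial_i$ of $R'$. The product $T=\prod\exp(\xi_i\partial_i)$, taken in any order, is an automorphism of $R'[[\xi]]$. It fixes $\Theta$ and restricts to the Taylor expansion on $R$. Put
$$Q=R'[[\xi]]/(T(I))\cong A'[[\xi]].$$
Write $R'=k'[[y]]$ with $\Theta'\subset y$.

*Step 1: the inequality.* Consider the finite $R$-module $R[[\xi]]/(T(I),(\xi)^d)$. Its reduction modulo $\mathfrak m$ is $A/(\Theta,\mathfrak m_A^d)$. By Nakayama's lemma the module is generated by the $\xi^\beta$ with $\beta\in\Delta_0$ and $|\beta|<d$. These monomials therefore generate $Q/(\xi)^d$ over $R'$.

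Filtering by powers of $(y)$, we see that $Q/\mathfrak m_Q^d$ is spanned over $k'$ by the $y^\gamma\xi^\beta$ of degree $<d$ with $\beta\in\Delta_0$. Let $l$ be the total number of variables $y,\xi$. The count gives the coefficientwise inequality
$$\chi'/(1-\tau)^{l+1}\le\chi/(1-\tau)^{l+1},$$
and hence $\chi'\le\chi$.

From now on assume equality. Then the $y^\gamma\xi^\beta$ with $\beta\in\Delta_0$ form a basis of $\operatorname{gr}Q$. Thus $y$ is a regular sequence on $\operatorname{gr}Q$, and so $\Theta'$ is transversal. Moreover, no nonzero series $\sum_{\beta\in\Delta_0}b_\beta\xi^\beta$ with $b_\beta\in R'$ vanishes in $Q$.

The set $\Delta_0$ is closed under decreasing exponents, and each $\alpha\in\Lambda$ is minimal outside it. Therefore
$$Tf_\alpha=\xi^\alpha+\sum_{\beta\in\Delta_0}b_{\alpha\beta}\xi^\beta,\qquad b_{\alpha0}=f_\alpha. \tag{1}$$

*Step 2: an $I'$-admissible test center $v$ satisfies $v(f_\alpha)\ge|\alpha|$.* Extend $v$ by giving each $\xi_i$ weight one. The $\partial_i$ lower $v$ by at most one, so $T$ does not lower $v$. Choose elements $g_j\in I'$ of orders $d_j$, with $v(g_j)\ge d_j$, whose initial forms generate $\operatorname{in}(I')$.

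The $\xi^\beta$ with $\beta\in\Delta_0$ span $(\operatorname{gr}Q)/(y)$. So each monomial $\xi^\gamma$ of degree $d$ can be written as
$$\xi^\gamma=p_\gamma+\sum_jq_j\,Tg_j+\rho_\gamma ,$$
where:

- $p_\gamma$ is a $k'$-combination of the $\xi^\beta$ of degree $d$ with $\beta\in\Delta_0$;
- $q_j\in k'[\xi]$ is homogeneous of degree $d-d_j$;
- $\rho_\gamma$ has order $\ge d$, and its part of degree $d$ lies in $(y)$.

The equation shows that $v(\rho_\gamma)\ge d$. If we give $y$ degree two and $\xi$ degree one, every term of $\rho_\gamma$ has degree $>d$.

Consequently, the iterated $R'$-linear substitution $\xi^\gamma\mapsto p_\gamma+\rho_\gamma$, applied each time to the remainder, converges and does not lower $v$. It gives an equality $\xi^\alpha=\sum_{\beta\in\Delta_0}b_\beta\xi^\beta$ in $Q$ with $v(b_\beta)\ge|\alpha|-|\beta|$. Such an expression is unique, so (1) gives $f_\alpha=-b_0$.

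*Step 3: the converse.* It suffices to show that $f_\alpha$ has order $|\alpha|$ in $R'$ and that the initial forms of the $f_\alpha$ generate $\operatorname{in}(I')$. Step 2 for $v=\operatorname{ord}_{R'}$ and formula (1) show that $Tf_\alpha$, hence also $f_\alpha$, has order exactly $|\alpha|$.

Let $\Phi_\alpha\in R[\xi]$ be the part of $Tf_\alpha$ of degree $|\alpha|$ in $\xi$. Modulo $\mathfrak m$, its leading monomial is $\xi^\alpha$. By Nakayama's lemma in each degree, the $\xi^\beta$ with $\beta\in\Delta_0$ generate the $R$-module $R[\xi]/(\Phi_\alpha)_\alpha$.

We have $\operatorname{in}(Tf_\alpha)\equiv\Phi_\alpha$ modulo $(y)$. So the $y^\gamma\xi^\beta$ with $\beta\in\Delta_0$ span $k'[y,\xi]/(\operatorname{in}Tf_\alpha)_\alpha$, and this ring maps isomorphically onto $\operatorname{gr}Q$. Applying $T^{-1}$ finishes the proof. ∎

**2.3.3. Normal flatness.**

**Lemma 2.6.** *Let $v$ be an $I$-admissible test center with all weights $\le1$ and with support $V(\mathfrak p)$. Let $F_a$ be the image of $\{v\ge a\}$ in $A$, and form the normalized basis in a presentation of $v$.*

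*(i) Every $g\in I$ can be written as $\sum q_\alpha f_\alpha$ with $v(q_\alpha)\ge v(g)-|\alpha|$.*

*(ii) We have $I\subset\mathfrak p$, the ideals $F_a$ with $a>0$ are $\mathfrak p$-primary, and $A$ is normally flat along $\mathfrak p$.*

*(iii) A member of the presentation of weight $b<1$ lies in no $F_a$ with $a>b$.*

*Proof.* Theorem 2.5 gives $v(f_\alpha)\ge|\alpha|$. Hence $x^\alpha$ involves only variables of weight one, and division by the $f_\alpha$ does not lower $v$. The remainder is supported on $\Delta$ and depends only on the class in $A$. This proves (i), and it identifies $F_a$ with the series supported on $\Delta$ of value $\ge a$. Part (iii) follows.

The set $\Delta$ is stable under multiplication by the variables of weight zero. So the graded pieces of $F$ are free over $R/\mathfrak p$, and the $F_a$ are primary. Raising all positive weights to one preserves admissibility. Freeness for this new center is normal flatness. ∎

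## 3. The invariants of a complete local ring

In this section $A$ is a complete local ring with divisors through its closed point. We treat the *weighted* case and the *classical* case in parallel.

### 3.1. The weighted invariant

**3.1.1. Weighted towers.** Choose an embedding $A=R/I$ whose boundary includes all the divisors, and take $\Theta=\emptyset$. Put $R_0=R$ and $B_0=B$, and let $\mathcal G_0$ be a Samuel family. Given $\mathcal G_{i-1}$ of order one on $R_{i-1}$, proceed as follows.

1. If $\mathcal G_{i-1}$ has a free contact, let $t_i$ be one and put $\varepsilon_i=0$. Otherwise let $t_i$ be a member of $B_{i-1}$ occurring in the linear part of a contact, and put $\varepsilon_i=1$.
2. Put $R_i=R_{i-1}/(t_i)$ and $B_i=B_{i-1}\setminus\{t_i\}$. Form $\mathcal F_i=C(\mathcal G_{i-1})$ using a derivation logarithmic along $B_i$, and put $\nu_i=\operatorname{ord}\mathcal F_i\ge1$.
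3. If $\nu_i=\infty$, stop and put $r=i$. Otherwise put $\mathcal G_i=\{(f^m,md\nu_i):(f,d)\in\mathcal F_i\}$, where $m$ makes the marks integral.

The *center of the tower* gives a lift of $t_i$ the weight $w_i=(\nu_1\cdots\nu_{i-1})^{-1}$. It gives weight zero to the remaining parameters, which are chosen to include $B_r$.

Note that $\varepsilon_i=1$ exactly when, for each $(f,d)\in\mathcal G_{i-1}$, the degree $d$ part of $f$ is a polynomial in $B_{i-1}$. Hence $\varepsilon_i=\nu_i=1$ implies $\varepsilon_{i+1}=1$.

To each parameter of weight $u>0$ of a test center attach the pair $(1/u,\varepsilon)$, where $\varepsilon=1$ for members of $B$ and $\varepsilon=0$ otherwise. The *type* of the center is the nondecreasing list of these pairs, followed by $\infty$. By the preceding observation, the center of a tower has type $(1/w_1,\varepsilon_1;\dots;1/w_r,\varepsilon_r;\infty)$.

**Proposition 3.1.** *The center $v$ of a tower is the unique $I$-admissible test center of maximal type.*

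*Proof.* Descending induction with Lemma 2.3 gives $\bar v(\mathcal G_{i-1})\ge w_i$ for all $i$. So $v$ is admissible.

Let $v'$ be admissible, with type at least that of $v$. Assume inductively that $t_1,\dots,t_{i-1}$ have weights $w_1,\dots,w_{i-1}$ in a presentation of $v'$ containing $B$, and that $\bar v'(\mathcal G_{i-1})\ge w_i$. The inequality of types forces all other weights to be at most $w_i$. So every contact $g$ of $\mathcal G_{i-1}$ satisfies $\bar v'(g)\ge w_i$.

If $\varepsilon_i=0$, Lemma 2.2(ii) puts $t_i$ into the presentation with weight $w_i$. If $\varepsilon_i=1$, then $t_i$ is already in the presentation. It occurs in the linear part of a contact, so it has weight $w_i$. In both cases Lemma 2.3 continues the induction. After $r$ steps the inequality of types forces all other weights to vanish, so $v'=v$. ∎

**3.1.2. The invariant.** We call $v$ the *canonical center* and put
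$$\operatorname{inv}(A)=(h;\varepsilon_1,\nu_1;\dots;\varepsilon_r,\nu_r).$$
When comparing invariants, we place $(\varepsilon_i,\nu_i)$ in position $i-c$ and fill all positions $\le-c$ with $(0,1)$.

The invariant and the *canonical filtration* $F$ induced by $v$ on $A$ do not depend on the embedding. By Lemma 2.1 it suffices to compare $(R,I)$ with $(R[[X]],(I,X))$. This change adds $X$ to the normalized basis and increases $c$ by one. Taking $t_1=X$ prefixes $(0,1)$ to the tower and leaves $F$ unchanged.

**Lemma 3.2.** *The support of the canonical center is $(\operatorname{Spec}A)_{\rm red}$ if and only if $A$ is resolved.*

*Proof.* The support is permissible by Lemma 2.6, which gives one implication.

Suppose that $A$ is resolved, and let $\mathfrak p=\sqrt I$. By Lemma 2.4 the $\mathfrak p$-adic valuation $v_{\mathfrak p}$ is an admissible test center. It has $c$ free parameters of weight one and no other positive weights.

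The ideal $\operatorname{in}(I)$ is generated by forms in the weight one parameters of the canonical center $v$, and its radical contains the linear forms of $\mathfrak p$. Thus $v$ has at least $c$ free parameters of weight one. Its type is then at most that of $v_{\mathfrak p}$, so $v=v_{\mathfrak p}$. ∎

### 3.2. The classical invariant

**3.2.1. History.** Each divisor now carries a *label*. The original divisors have label $\infty$. An exceptional divisor is labelled by the value of the invariant on the center that created it.

A divisor is *old at level $i$* if its label does not begin with the entries $(h,s_0;\dots;\nu_i)$ already computed at the given point. For $i=0$ we compare only $h$. The invariant does not increase under the blowings up (Lemma 4.3), so this is the usual notion of an old divisor.

**3.2.2. Classical towers.** Let $O_0$ be the set of divisors that are old at level zero, and let $B_0$ be the set of the others. We require $B_0$ to be transversal.

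Choose a *minimal* embedding $R_0=R$ with $B=\Theta=B_0$. Minimal means that $I\subset\mathfrak m^2$, or that $I$ is generated by one parameter when $A$ is regular. This condition can be read from $\chi$. Lift the equations of $O_0$ to $R$, and choose a Samuel family $\mathcal H_0$. At each level put
$$s_i=|O_i|,\qquad \mathcal G_i=\mathcal H_i\cup\{(e,1):e\in O_i\}.$$
For $i\ge1$ proceed as follows.

1. Choose a contact $t_i$ of $\mathcal H_{i-1}$ which is free with respect to $B_{i-1}$. Put $R_i=R_{i-1}/(t_i)$ and $\mathcal F_i=C(\mathcal G_{i-1})$. All derivations used in this step must be logarithmic along $B_{i-1}$.
2. If $\mathcal F_i$ is zero, put $\nu_i=\infty$. Otherwise put $\mu_{i,e}=\operatorname{ord}_e\mathcal F_i$ for $e\in B_{i-1}$, and $\nu_i=\operatorname{ord}\mathcal F_i-\sum_e\mu_{i,e}$.
3. If $\nu_i\in\{0,\infty\}$, stop and put $r=i$. Otherwise let $O_i$ consist of the members of $B_{i-1}$ that are old at level $i$, and put $B_i=B_{i-1}\setminus O_i$. For sufficiently divisible $m$, choose a generator $M$ of the ideal $\prod_e(e)^{m\mu_{i,e}}$ and define the companion family
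$$\mathcal H_i=\{(f^m/M^d,\ md\nu_i):(f,d)\in\mathcal F_i\}\cup\{(M,\ m(1-\nu_i))\}.$$
The last pair is omitted if $\nu_i\ge1$.

We have $\operatorname{ord}\mathcal F_i\ge1$ and $\operatorname{ord}\mathcal H_i=1$. A partial tower ending with $\mathcal H_i$ can be continued by one step exactly when $\mathcal H_i$ has order one modulo the ideal $(B_i)$. In that case a partial derivative in the variables outside $B_i$ supplies the contact. The condition is automatic when $B_i=\emptyset$.

Put $\operatorname{inv}(A)=(h,s_0;\nu_1,s_1;\dots;\nu_r)$. We call $A$ *good* if a complete tower exists and all its labels are $\ge\operatorname{inv}(A)$. If all labels are $\infty$, then $A$ is good.

**Proposition 3.3.** *Two partial towers of the same length have the same numbers $\nu_i,s_i,\mu_{i,e}$. If one of them can be continued, so can the other.*

*Proof.* By Lemma 2.1 we may use the same $R$ for both towers. Let $\Sigma_0$ be the set of $I$-admissible test centers. For $i\ge1$, let $\Sigma_i$ be the set of centers $v$ on $R$ such that:

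- $v$ has a presentation containing $t_1,\dots,t_i$ with weight one and containing $B_{i-1}$;
- the weights outside $B_i$ are $\le1$;
- $\bar v(\mathcal H_i)\ge1$.

Put $\Sigma_i^+=\{v\in\Sigma_i:v(e)\ge1\text{ for }e\in O_i\}$. An admissible center has value $\ge1$ on $I$, so $\Sigma_0^+$ does not depend on the lifts of $O_0$. We claim:

$(*)$ A center $v$ lies in $\Sigma_{i-1}^+$ if and only if it has a presentation containing $B_{i-1}$ and $t_1,\dots,t_i$, in which the $t_j$ have weight one and all weights outside $B_{i-1}$ are $\le1$, and $\bar v(\mathcal F_i)\ge1$.

Indeed, for $v\in\Sigma_{i-1}^+$ logarithmic derivations lower $\bar v$ by at most one. Hence $v(t_i)\ge1$, and Lemmas 2.2(ii) and 2.3 apply. Conversely, Lemma 2.3 gives $\bar v(\mathcal G_{i-1})\ge1$. For $i>1$, Lemma 2.2(ii) then puts $O_{i-1}$ into a presentation containing $t_1,\dots,t_{i-1}$ and $B_{i-1}$.

Next put $\rho(v)=\nu_i+\sum_e\mu_{i,e}v(e)$. By the definition of the companion family,
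$$\bar v(\mathcal H_i)\ge1\iff\bar v(\mathcal F_i)\ge\rho(v)\ge1. \tag{2}$$
In particular, $\Sigma_i\subset\Sigma_{i-1}^+$.

Assume inductively that the two towers have the same $\Sigma_{i-1}^+$. By $(*)$ we have two tests.

- For $0<u<1$, we have $\operatorname{ord}\mathcal F_i\ge1/u$ exactly when $\Sigma_{i-1}^+$ contains a center with $i$ weights equal to one and all others equal to $u$.
- For $b>0$, we have $\mu_{i,e}\ge1/b$ exactly when $\Sigma_{i-1}^+$ contains a center with $v(e)=b$ whose positive weights are $b$ and $i$ ones.

So the towers have the same $\mu_{i,e}$ and $\nu_i$, and hence the same $O_i$.

It remains to compare the sets $\Sigma_i$. Let $v\in\Sigma_i$ have presentation $(t,y)$, where $t=(t_1,\dots,t_i)$ and $y\supset B_{i-1}$. Use primes for the second tower. If $\rho(v)=1$, then $v\in\Sigma'_i$ by $(*)$ and (2).

If $\rho=\rho(v)>1$, divide the weights of $y$ by $\rho$. This gives a center $v_\rho\le v$ which lies in $\Sigma_{i-1}^+$, so $v_\rho(t'_j)\ge1$. The linear parts of the $t'_j$ therefore lie in the span of $t$ and $B_{i-1}$. It follows that $(t',y)$ is a system of parameters, and by Lemma 2.2(i) it presents both $v_\rho$ and $v$. On $R/(t')$ we obtain $\bar v(\mathcal F'_i)=\rho\,\bar v_\rho(\mathcal F'_i)\ge\rho$. Thus $v\in\Sigma'_i$. By symmetry $\Sigma_i=\Sigma'_i$, which completes the induction.

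Finally, if the tower can be continued, Lemma 2.2 shows that every center in $\Sigma_i$ has at least $i+1$ parameters of weight one outside $B_i$. If it cannot be continued, then $\mathcal H_i$ has order $>1$ modulo $(B_i)$. Giving $B_i$ large weights, and the other parameters of $R_i$ a weight slightly below one, produces a center in $\Sigma_i$ with only $i$ such parameters. So $\Sigma_i$ determines whether the tower can be continued. ∎

**3.2.3. The classical center.** Assume that $A$ is good. If $\nu_r=\infty$, put $S=\emptyset$. If $\nu_r=0$, let $S$ range over the minimal subsets of $B_{r-1}$ with $\sum_{e\in S}\mu_{r,e}\ge1$. Put
$$C_S=V(t_1,\dots,t_r,S),$$
and let $v_S$ be the order along $C_S$.

By $(*)$, the center $v_S$ lies in $\Sigma_{r-1}^+$, hence in every $\Sigma_i^+$. So $C_S$ lies in all divisors outside $B_{r-1}\setminus S$ and is transversal to the others. It is permissible by Lemma 2.6.

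Order sets of divisors lexicographically by their characteristic functions. Choose $S$ so that the set $J$ of divisors containing $C_S$ is largest. In the classical case the *canonical center* is this $v_S$, and $F$ denotes the filtration it induces on $A$.

To treat the two cases together, put $\iota=\operatorname{inv}$ in the weighted case and $\iota=(\operatorname{inv},J)$ in the classical case. In the weighted case every $A$ is considered good.

### 3.3. Regular homomorphisms

**Proposition 3.4.** *Let $A\to A'$ be a regular homomorphism of complete local rings, and let $p\in\operatorname{Spec}A$ be the image of the closed point.*

*(i) If $A$ is good, then $A'$ is good and $\operatorname{inv}(A')\le\operatorname{inv}(A)$. A tower starting from a normalized basis pulls back to a tower of $A'$ as long as the entries agree. In particular, $\mathcal F_i$ pulls back if all entries preceding $\nu_i$ agree.*

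*(ii) If $A$ is good, then $\operatorname{inv}(A')=\operatorname{inv}(A)$ exactly when $p$ lies in the support of the canonical center (weighted case) or in some $C_S$ (classical case). In both cases $\iota(A')\le\iota(A)$, with equality exactly when $p$ lies in the support of the canonical center. The canonical filtration then pulls back to that of $A'$.*

*(iii) If the homomorphism is local and $A'$ is good, then $A$ is good.*

*Proof.* Lift the homomorphism to $R\to R'$. By Theorem 2.5 we have $h'\le h$. If $h'=h$, then $c'=c$ and the normalized basis remains a Samuel family.

*The weighted case.* Suppose that $\mathcal G_{i-1}$ pulls back. It has order one after pullback, so its contacts remain non-units. A free contact thus remains a free contact, and $\varepsilon'_i\le\varepsilon_i$.

Suppose that $\varepsilon'_i=\varepsilon_i=1$. There is a contact $g$ for which $\partial g/\partial t_i$ is a unit. If $t_i$ became a unit, this derivation would kill the whole new boundary, and $g$ would be free. Hence $t_i$ remains in the boundary and is still an allowed choice.

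So $\mathcal F_i$ pulls back whenever $\varepsilon'_i=\varepsilon_i$, and then $\nu'_i\le\nu_i$. If equality holds, $\mathcal G_i$ pulls back. This proves (i), and shows that equal invariants force all $t_i$ to vanish at $p$.

Conversely, let $p$ lie in the support of $v$. Then $h'=h$ by Lemmas 2.6 and 2.4. The pullback of $v$ is an admissible test center of the same type. By (i) and Proposition 3.1 it is canonical, and the invariants are equal.

*The classical case.* If $h'<h$, all divisors are old at level zero for $A'$, so a tower exists. Otherwise suppose that $\mathcal H_i$ pulls back. The set $O'_i$ consists of the members of $O_i$ that remain non-units, so $s'_i\le s_i$. The element $t_{i+1}$ remains an allowed contact.

If $s'_i=s_i$, then $\mathcal F_{i+1}$ pulls back, with the same exponents $\mu_{i+1,e}$ for the surviving divisors. The orders of the elements $f^m/M^d$ do not increase, so $\nu'_{i+1}\le\nu_{i+1}$. If equality holds and the tower continues, $\mathcal H_{i+1}$ pulls back.

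All labels are $\ge\operatorname{inv}(A)$. So once an entry drops, all remaining divisors are old at the next test, and the tower of $A'$ can be completed. This proves (i).

If the invariants are equal, the $t_i$ vanish at $p$ and $\mathcal F_r$ has order $\ge1$ there. Hence $p$ lies in some $C_S$. Conversely, let $p\in C_S$. Then $h'=h$, and every $\mathcal G_i$ has order $\ge1$ at $p$ because $v_S\in\Sigma_i^+$. So no entry drops. The minimal subsets for $A'$ are those minimal subsets for $A$ whose members all vanish at $p$. This gives the assertions about $\iota$.

For (iii), the ring $\operatorname{gr}A'$ is a polynomial ring over $\operatorname{gr}A\otimes_kk'$, so transversality descends. Local morphisms preserve orders, including orders modulo $(B_i)$. So a partial tower of $A$ pulls back, its pullback can be continued by Proposition 3.3, and hence the tower itself can be continued. The two invariants are equal. ∎

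### 3.4. The vertex

Let $A$ be good, with canonical center $v$. Let $N$ be the least common denominator of its weights, so that $N=1$ in the classical case. Consider the extended Rees algebra
$$\mathcal R=\bigoplus_{j\in\mathbb Z}F_{j/N}\,\sigma^{-j}\subset A[\sigma^{\pm1}].$$
Its *vertex* is the maximal ideal $(\mathfrak m_A,\sigma,\mathcal R_{>0})$. Let $A^\sharp$ be the completion at the vertex.

For a divisor $e$ put $b_e=\max\{a\le1:e\in F_a\}$. By Lemma 2.6(iii), $b_e=v(e)$ for $e\in B$. The divisors of $A^\sharp$ are the $e/\sigma^{Nb_e}$, followed by $\sigma$. In the classical case $\sigma$ has label $\operatorname{inv}(A)$.

**Proposition 3.5.** *The ring $A^\sharp$ is good and $\operatorname{inv}(A^\sharp)=\operatorname{inv}(A)$. For a suitable tower of $A$, the elements $t_i^\sharp=t_i/\sigma^{Nv(t_i)}$ are the parameters of a tower of $A^\sharp$. In the classical case with $\nu_r=0$, the exponents $\mu_{r,e}$ are unchanged and $\mu_{r,\sigma}=\sum_{e\in S}\mu_{r,e}-1$.*

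*Proof.* Choose a presentation $x$ of $v$ ending with $B$. The same construction applied to $R$ gives $R^\sharp=k[[x',\sigma]]$, where $x_j=\sigma^{Nv(x_j)}x'_j$. Inspection of monomials shows:

$(**)$ If all weights are $\le u$, $v(f)\ge ud$ and $Nud\in\mathbb N$, then $f/\sigma^{Nud}$ has order $\ge d$ and has the same degree $d$ part as $f$, with $x'$ in place of $x$.

By Lemma 2.6(i), the ideal $I^\sharp$ of $A^\sharp$ is generated by the elements $f_\alpha^\sharp=f_\alpha/\sigma^{N|\alpha|}$. By $(**)$, $\operatorname{in}(I^\sharp)$ contains $\operatorname{in}(I)$, so $\chi^\sharp\le\chi$.

The completion of $R^\sharp$ at the prime $(x')$ is $k((\sigma))[[x']]$. It receives a local morphism from $R$, and $I$ and $I^\sharp$ generate the same ideal in it. Theorem 2.5 thus gives $\chi\le\chi^\sharp$. Hence $\operatorname{gr}A^\sharp=(\operatorname{gr}A)[\sigma]$, the $f_\alpha^\sharp$ are a normalized basis, and $\sigma$ may be added to a transversal set.

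Since $f_\alpha^\sharp\in(x')^{|\alpha|}$, the $(x')$-adic valuation is admissible. Lemmas 2.6 and 2.4 give $h^\sharp=h$.

Now take a tower of $A$ starting from the $f_\alpha$. Put $u_i=w_{i+1}$ in the weighted case and $u_i=1$ in the classical case. On $R_i$ the center $\bar v$ has weights $\le u_i$, and $\bar v(\mathcal G_i)\ge u_i$. Make the following replacements.

- Replace each $(f,d)$ in $\mathcal G_i$ or $\mathcal F_{i+1}$ by $(f/\sigma^{Nu_id},d)$. The exponents are integers by the recursion for the marks.
- Replace each derivation $D$ of $R_i$ by $\sigma^{Nu_i}D$, where $D\sigma=0$. By Lemma 2.2(iii) this is a derivation of $R_i^\sharp=R^\sharp/(t_1^\sharp,\dots,t_i^\sharp)$. It is logarithmic if $D$ is.

These replacements commute with forming contacts and coefficient families. By $(**)$ they preserve the linear parts of contacts and the equalities $\operatorname{ord}\mathcal G_i=1$. In the weighted case they therefore preserve all $\varepsilon_i$ and $\nu_i$, and we are done.

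In the classical case we have $\bar v(\mathcal F_i)=\rho(v)$ whenever $\nu_i<\infty$. The inequality $\ge$ follows from (2), and is trivial if $\nu_i=0$. The inequality $\le$ holds because $\bar v\le\operatorname{ord}$ on the elements $f^m/M^d$.

Thus the transform of $\mathcal F_i$ has order $\rho(v)-1$ along $\sigma$, and its orders along the other divisors are unchanged. Its monomial is $M/\sigma^{m(1-\nu_i)}$, and its residual elements are $(f^m/M^d)/\sigma^{md\nu_i}$. By $(**)$, the number $\nu_i$ is unchanged, and the companion family is the transform of $\mathcal H_i$. The divisor $\sigma$ is not old at any level, so the $s_i$ are unchanged as well. ∎

## 4. Resolution of quasi-excellent schemes

For a pair $(Z,E)$ with $Z$ a scheme, define goodness, $\operatorname{inv}(z)$ and $\iota(z)$ using $\widehat{\mathcal O}_z$. By (F1) and Proposition 3.4 these are compatible with regular morphisms. So they make sense on stacks, and all constructions below descend from smooth charts.

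The morphism $\operatorname{Spec}\widehat{\mathcal O}_z\to Z$ is regular. Hence generizations of a good point are good, and $\iota$ does not increase under generization. We write $C_z\subset\operatorname{Spec}\widehat{\mathcal O}_z$ for the support of the canonical center. In §§4.1–4.3 we assume that all points of $Z$ are good.

### 4.1. Spreading out

**Theorem 4.1.** *Let $\eta\in Z$ have closure $V$. The invariant, and in the classical case the exponents $\mu_{i,e}$, are constant on a dense open subset of $V$. Consequently, $\operatorname{inv}$ and $\iota$ are upper semicontinuous and take finitely many values.*

*Proof.* The last assertion follows from the first by noetherian induction and the inequality under generization.

*Step 1: uniform embeddings.* By quasi-excellence and generic flatness, we may shrink $Z$ to an affine scheme in which $V$ is regular and $Z$ is normally flat along $V$. We may also assume that each divisor is principal and either contains $V$ or misses it.

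After shrinking again, choose generators $x_1,\dots,x_n$ of the ideal $\mathfrak p$ of $V$ which define an embedding of $\widehat{\mathcal O}_\eta$ of the kind required in §3.1 or §3.2. The list includes the equations of $B$, and it may include zero.

For $y\in V$, choose a coefficient field $k_y$ and lifts $\zeta$ of parameters of $\mathcal O_{V,y}$. We obtain a surjection
$$R_y=k_y[[\zeta,x]]\longrightarrow\widehat{\mathcal O}_y .$$
The completion $R'_y$ of $R_y$ at $(x)$ is an embedding of a local regular extension of $\widehat{\mathcal O}_\eta$. So it has the invariant and the exponents of $\eta$. By Lemma 2.4, $\chi$ and $h$ are the same at $y$ and at $\eta$. In particular, $R_y$ is an embedding of the required kind.

By (F2), the leading monomials of the normalized basis $f_{\alpha,y}$ involve only $x$. By Lemma 4.4(i) below, only finitely many sets $\Lambda$ occur.

*Step 2: the limit of the slices.* Suppose that the set $Y$ of points whose data differ from those of $\eta$ is dense in $V$. Choose an ultrafilter on $Y$ containing $Y\cap U$ for every nonempty open $U\subset V$. "Almost all" refers to this ultrafilter. We may assume that $\Lambda$ is independent of $y$.

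Let $K$ be the ultraproduct of the fields $k_y$. For elements $g_y\in R_y$, define $\lim g_y\in K[[x]]$ by setting $\zeta=0$ and taking the class of each coefficient in $K$. This operation respects sums, products and the derivations $\partial/\partial x_j$. A coefficient that is nonzero in the limit is nonzero for almost all $y$, so
$$\operatorname{ord}g_y\le\operatorname{ord}(\lim g_y)\quad\text{for almost all }y. \tag{3}$$

Put $f_\alpha=\lim f_{\alpha,y}$ and $A_\infty=K[[x]]/(f_\alpha)_\alpha$. For each $d$, finite-dimensional linear algebra identifies $A_\infty/(x)^d$ with the ultraproduct of the rings
$$k_y[[x]]/\big((x)^d,\ f_{\alpha,y}|_{\zeta=0}\big)=\mathcal O_y/(\zeta,\mathfrak p^d).$$
Each of these rings has as a basis the monomials in $x$ of degree $<d$ with exponents in $\Delta$. So the $f_\alpha$ are the normalized basis for $A_\infty$.

The identifications also give a homomorphism $\mathcal O(Z)\to A_\infty$ sending $x$ to $x$. By the choice of ultrafilter, the induced map $\mathcal O(V)\to K$ is injective. We therefore get a local homomorphism $\widehat{\mathcal O}_\eta\to A_\infty$ whose closed fiber is $K$.

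The map $\operatorname{gr}\widehat{\mathcal O}_\eta\otimes K\to\operatorname{gr}A_\infty$ is surjective. By normal flatness, both sides have dimension $\operatorname{rank}(\mathfrak p^d/\mathfrak p^{d+1})$ in degree $d$, so the map is bijective. The local flatness criterion and (F1) show that $\widehat{\mathcal O}_\eta\to A_\infty$ is regular. Thus $A_\infty$ is good, and it also has the invariant and the exponents of $\eta$.

*Step 3: the limit of the towers.* We construct partial towers at almost all $y$ with the following properties:

- their marks are independent of $y$;
- their numerical data are those of $\eta$;
- their limit is a partial tower of $A_\infty$.

The normalized bases, together with lifts of $O_0$ in the classical case, start the induction.

Suppose that the towers have been constructed up to $\mathcal G_{i-1}$. Continue the limit tower using a contact of the form $g=\partial^\gamma f$, where $\partial^\gamma$ is a partial derivative in the remaining $x$-variables. Put $g_y=\partial^\gamma f_y$.

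If $g$ is free, it has a nonzero linear coefficient at some non-boundary variable $x_j$. The same holds for almost all $g_y$, so we may take $t_{i,y}=g_y$. This element lies in $(x)$, because the partial tower pulls back to $R'_y$ by Proposition 3.4(i). Replace $x_j$ by $g_y$. This change of coordinates preserves $(x)$ and $\zeta$. It commutes with limits, since each new coefficient is given by a universal formula in finitely many old ones.

In the remaining case we are in the weighted setting and $\varepsilon_i(\eta)=1$. Then $\varepsilon_i(y)=1$, since $\operatorname{inv}(y)\ge\operatorname{inv}(\eta)$. The boundary variable chosen in the limit occurs in the linear part of almost all $g_y$, and we take it as $t_{i,y}$.

In either case, form the coefficient families using $\partial/\partial t_{i,y}$. Then $\lim\mathcal F_{i,y}$ is the coefficient family of the limit tower, and $\mathcal F_{i,y}$ pulls back to a coefficient family of a tower on $R'_y$. Both of these towers have the data of $\eta$. Together with (3), this gives for almost all $y$
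$$\operatorname{ord}\mathcal F_{i,y}\le\operatorname{ord}(\lim\mathcal F_{i,y})=\operatorname{ord}_{R'_y}\mathcal F_{i,y}\le\operatorname{ord}\mathcal F_{i,y}.$$

Orders along divisors are preserved by $R_y\to R'_y$. So in the classical case the exponents $\mu_{i,e}$ at $y$ equal those of $\eta$, and hence those of the limit. Therefore $\nu_i$ and $O_i$ also agree. Using the same $m$ and the same monomial $M$ for all $y$, we see that the formation of $\mathcal G_i$ commutes with limits.

The induction stops after at most $n$ steps. Almost all $y$ then have the data of $\eta$, which contradicts the definition of $Y$. ∎

### 4.2. Algebraization

Let $Z^*$ be the closed set of points at which $\iota$ is not locally constant. By Theorem 4.1 and Proposition 3.4, we have $z\notin Z^*$ exactly when $C_z=(\operatorname{Spec}\widehat{\mathcal O}_z)_{\rm red}$.

Thus $Z^*$ is compatible with regular morphisms, and the pair is resolved outside $Z^*$. In the weighted case $Z^*$ is exactly the non-resolved locus, by Lemma 3.2.

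**Theorem 4.2.** *Assume that $Z^*\neq\emptyset$, and let $V$ be the reduced maximum locus of $\iota$ on $Z^*$. Then $V$ is permissible and nowhere dense. There is a unique filtration $F$ of $\mathcal O_Z$ by coherent ideals which is trivial outside $V$ and completes to the canonical filtration at every point of $V$.*

*Proof.* Let $z\in V$. The locus where $\iota=\iota(z)$ in $\operatorname{Spec}\widehat{\mathcal O}_z$ is $C_z$. By Lemma 2.4, $C_z$ lies in every irreducible component. Since $z\in Z^*$, some generic point lies outside $C_z$, and it specializes to every point of $C_z$. Hence $C_z$ maps into $Z^*$, and it is the preimage of $V$.

The completion morphism is regular, so this equality holds scheme-theoretically. Thus $V$ is permissible. It is nowhere dense because $Z^*$ contains no generic point of $Z$.

At a generic point $\eta$ of $V$, the set $C_\eta$ is the closed point. So the ideals of the canonical filtration are open and come from $\mathcal O_\eta$. Define $F_a$ to be the ideal of the schematic closure of the corresponding artinian subschemes, taken over all such $\eta$.

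Let $z\in V$ and $a>0$, and let $\mathfrak p\subset\mathcal O_z$ be the ideal of $V$. The ideal $F_a\mathcal O_z$ is $\mathfrak p$-primary, and $\mathfrak p\widehat{\mathcal O}_z$ is prime. So $F_a\widehat{\mathcal O}_z$ is primary, by flat base change of associated primes. The canonical ideal at $z$ is primary to the same prime, by Lemma 2.6. By Proposition 3.4(ii), both ideals become the canonical ideal after completing at the generic point of $C_z$. Hence they are equal. ∎

### 4.3. Blowings up

The number $N$ of §3.4 is constant on $V$. Put $\mathcal R=\bigoplus_jF_{j/N}\sigma^{-j}$. This algebra is generated in degrees between $-1$ and $N$, as one checks on completions. The blowing up of the canonical center is
$$Z'=\big[(\operatorname{Spec}_Z\mathcal R\setminus V(\mathcal R_{>0}))/\mathbb G_m\big].$$
It is proper and of Deligne–Mumford type over $Z$, it is an isomorphism outside $V$, and it commutes with flat base change [QR]. In the classical case it is the ordinary blowing up of $V$.

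The numbers $b_e$ are locally constant on $V$, because the ideals $F_a$ are locally primary. So the equations $e/\sigma^{Nb_e}$ and $\sigma$ define a family $E'$ of Cartier divisors on $Z'$.

In the classical case with $\nu_r=0$, put $\mu(z)=\sum_e\mu_{r,e}$.

**Lemma 4.3.** *All points of $Z'$ are good. If $z'$ lies over $z\in V$, then $\operatorname{inv}(z')\le\operatorname{inv}(z)$. Equality is possible only in the classical case with $\nu_r=0$. In that case $\mu(z')<\mu(z)$, and any common denominator of the $\mu_{r,e}$ at $z$ is also one at $z'$.*

*Proof.* Nothing changes outside $V$. A point $z'$ over $z\in V$ is represented by a homogeneous prime of $\mathcal R\otimes k(z)$ which does not contain $\mathcal R_{>0}$. This prime is a generization of the vertex over $z$. Lift it to a point $q$ of $\operatorname{Spec}A^\sharp$, where $A=\widehat{\mathcal O}_z$.

Propositions 3.5 and 3.4 show that $z'$ is good and that $\operatorname{inv}(z')\le\operatorname{inv}(z)$. If equality holds, then $t_1^\sharp,\dots,t_r^\sharp$ vanish at $q$. When $\nu_r=\infty$, these elements generate $\mathcal R_{>0}A^\sharp$, so equality is impossible.

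When $\nu_r=0$, the same ideal is generated by the $t_i^\sharp$ and the transforms of the members of $S$. So in the case of equality, the transform of some $e_0\in S$ is a unit at $q$. Proposition 3.5 and the minimality of $S$ give
$$\mu(z')\le\mu(z)-\mu_{r,e_0}+\sum_{e\in S}\mu_{r,e}-1<\mu(z).$$
The assertion about denominators follows from the same proposition. ∎

### 4.4. The main results

**4.4.1. Well-ordering.** The following lemma is well known; compare [Mac].

**Lemma 4.4.** *Fix the number of variables.*

*(i) Only finitely many monomial ideals have a given Hilbert series.*

*(ii) The Hilbert series of graded quotients of polynomial rings over fields form a well-ordered set.*

*Proof.* Any sequence of monomial ideals has a subsequence $L_j$ that stabilizes in each degree. The limit ideal $L$ is finitely generated, so $L\subset L_j$ for large $j$.

If the quotients have equal Hilbert series, then $L_j=L$ for large $j$. This proves (i). If their series strictly decrease, each exceeds the series of the quotient by $L$, contradicting $L\subset L_j$. Passing to leading ideals proves (ii). ∎

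**Lemma 4.5.** *The invariants of rings whose towers use embeddings of dimension at most $n$ form a well-ordered set.*

*Proof.* Consider a strictly decreasing sequence of invariants. By Lemma 4.4 we may pass to a subsequence on which $\dim R$, $c$, $h$ and $\Lambda$ are constant. The marks of $\mathcal G_0$ are then bounded.

If the marks of $\mathcal G_{i-1}$ are at most $D$, then $\nu_i\in\frac1{D!}\mathbb N\cup\{\infty\}$, and we may take $m=D!$. Once $\nu_i$ is fixed, the marks of $\mathcal G_i$ are bounded too. So the entries stabilize one after another. There are at most $n$ levels, which gives a contradiction. ∎

**4.4.2. Resolution.**

*Proof of Theorems 1.1 and 1.2.* Starting from $(Z,E)$, blow up the canonical center of $Z_j$, with support $V_j$, as long as $Z_j^*\ne\emptyset$. By Lemma 4.3 all points remain good, so Theorems 4.1 and 4.2 apply at every step.

Let $a_j$ be the maximum of $\operatorname{inv}$ on $Z_j^*$. By Lemma 4.3 the sequence $a_j$ is nonincreasing, and in the weighted case it is strictly decreasing.

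Under a regular morphism, $V_j$ pulls back either to the empty set or to the support of the canonical center, with its filtration. So functoriality will follow once we prove termination.

Functoriality for open immersions then shows that the sequence is trivial over $Z\setminus Z^*$. In the weighted case this is the resolved locus. Away from $E$, a classical tower is also a weighted tower, so $Z\setminus Z^*$ contains the resolved locus of $Z\setminus E$. If the sequence stops, the last pair is resolved. It remains to prove termination.

Suppose that the sequence is infinite and that $a_j$ is not eventually constant. The sets
$$W_j=\{z\in Z_j^*:\operatorname{inv}(z)\ge a_l\text{ for some }l\}$$
are closed and nonempty, and $W_{j+1}$ maps into $W_j$. By properness, their images form a decreasing sequence of nonempty closed subsets of $Z$. These have a common point $z$.

The maximum of $\operatorname{inv}$ on the fiber of $Z_j^*$ over $z$ lies between $a_j$ and some $a_l$. So these maxima contain an infinite strictly decreasing sequence.

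On the other hand, the dimensions of the embeddings over $z$ are bounded. To see this, pull back to a smooth chart of $Z$ and work on étale charts of the $Z_j$. In the classical case, a blowing up with regular center does not increase the embedding dimension. In the weighted case, the blowing up of an embedding $\operatorname{Spec}R$ is a regular Deligne–Mumford stack of dimension $\dim R$ with snc boundary. It supplies embeddings of dimension at most $\dim R$ at all points above the closed point. This bound contradicts Lemma 4.5.

Hence $a_j$ is eventually equal to some $a$. This is impossible in the weighted case, so Theorem 1.1 is proved.

In the classical case, put $Y_j=\{z\in Z_j^*:\operatorname{inv}(z)=a\}$ for large $j$. By Proposition 3.4(ii), $V_j$ is a union of irreducible components of $Y_j$. If $a$ ends with $\infty$, then $Y_{j+1}\cong Y_j\setminus V_j$ has fewer components than $Y_j$. This cannot continue forever.

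If $a$ ends with $0$, assign to each component of $Y_j$ the maximum of $\mu$ on it. By Theorem 4.1 and Lemma 4.3, these numbers have a common denominator independent of $j$. The components of $Y_{j+1}$ are of two kinds:

- strict transforms of components not contained in $V_j$, whose numbers have not increased;
- components lying over a component of $V_j$, whose numbers are smaller than the number of that component.

So the finite multiset of these numbers strictly decreases in the multiset order. This order is well-founded, which gives the final contradiction. ∎

**4.4.3. Marked ideals.**

*Proof of Theorem 1.3.* At a point $x$ with $\operatorname{ord}_x\mathcal I\ge d$, put $R_0=\widehat{\mathcal O}_x$. Let $B_{-1}$ consist of all divisors through $x$, and let $\mathcal F_0$ consist of generators of $\mathcal I$, each marked by $d$. Apply steps 2 and 3 of §3.2.2 already at level zero. This defines $\operatorname{inv}(x)=(\nu_0,s_0;\nu_1,\dots)$. At all other points put $\operatorname{inv}=-\infty$.

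Level zero now has the same form as the higher levels, so the arguments concerning $h$ and Samuel families are not needed. The inductions start as follows.

- In Proposition 3.3, define $\Sigma_{-1}^+$ by $(*)$ with $i=0$. It depends only on $(\mathcal I,d)$ and the boundary.
- In Proposition 3.4, the family $\mathcal F_0$ pulls back by definition. If its order falls below one, the invariant drops to $-\infty$.
- In Proposition 3.5, the transform of $\mathcal F_0$ generates the controlled transform $\sigma^{-d}\mathcal I$.
- In Theorem 4.1, take $x_1,\dots,x_n$ to be parameters along $V$. Then $R_y=\widehat{\mathcal O}_y$ and $A_\infty=K[[x]]$. Use the same generators of $\mathcal I$ at every $y$. If $\operatorname{ord}_\eta\mathcal I<d$, then (3) gives the same inequality at almost all $y$.

The inductive steps are unchanged. In §§4.2–4.4, replace $Z^*$ by the closed set $\{\operatorname{ord}\mathcal I\ge d\}$. This set is nowhere dense, and it contains each $C_S$ because $v_S\in\Sigma_{-1}^+$. In Lemma 4.5 the initial marks are all equal to $d$. We obtain a finite functorial sequence which stops exactly when the locus of order $\ge d$ is empty. ∎

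**4.4.4. Two examples.** For Abramovich's ideal $(x^2,y^2,xyz)$, a Samuel family at the origin is $\{(x^2,2),(y^2,2),(xyz,3)\}$. The canonical center gives $x,y,z$ weight one. On the $z$-chart of its blowing up, the scheme is $V(x'^2,y'^2,x'y')$, which is normally flat along its reduction. One step resolves it.

For $l\ge2$, the ideal $(x^2-xz^l,xy)$ defines the union of a plane and a tangent curve. Its canonical center has weights $(1,1,1/l)$. The transformed components $V(x')$ and $V(x'-z'^l,y')$ meet only in the removed locus $x'=y'=z'=0$. Again one step suffices, and no normalization is used.
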